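\documentclass[11pt]{article}
\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{defn}{Definition}
\newtheorem{eg}{Example}

\newcommand{\Ing}{\mathrm{Ing}}
\newcommand{\ol}{\overline}
\newcommand{\calK}{\mathcal{K}}

\title{On the Entropy Regions of Markov Random Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
Fix an undirected graph $G$, and consider the Markov random fields represented by $G$. Yeung, Al-Bashabsheh, Chen, Chen, and Moulin showed that their $I$-Measure is always nonnegative exactly when every component of $G$ is a path, and that Markov chains obey no non-Shannon-type inequality. We determine all the graphs with the latter property: every component must be a path, a cycle, a tree with three leaves, or a triangle with at most one pendant path at each corner. For every other graph, we prove that the closure of the set of entropy functions is not semialgebraic, so that no finite system of polynomial inequalities describes it. The case of a complete graph shows that the almost entropic cone $\ol{\Gamma_n^*}$ is not semialgebraic for any $n\ge4$, which answers a question of G\'omez, Mej\'ia, and Montoya.
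\end{abstract}

\section{Introduction}

A Markov random field (MRF) is a family of random variables whose conditional independencies are prescribed by a graph. Converse proofs in information theory often combine such constraints with inequalities between entropies. It is therefore natural to ask, for a given graph, which inequalities hold and whether finitely many of them imply the rest.

We work with discrete random variables of finite entropy, and logarithms are in base~2. Graphs are finite, simple, and undirected. For a graph $G=(V,E)$ we put $n=|V|$, and for $S\subset V$ we write $X_S=(X_i,i\in S)$.

\begin{defn}[Markov Random Field]
Random variables $X_i,i\in V$ form an MRF represented by $G$ if $X_{V_1}$ and $X_{V_2}$ are conditionally independent given $X_U$ whenever $V$ is the disjoint union of $U,V_1,V_2$ and no edge joins $V_1$ to $V_2$.
\end{defn}

The \emph{entropy function} of $X_i,i\in V$ is the map $S\mapsto H(X_S)$. Let $\Gamma_n^*$ be the set of all entropy functions, and let $\Gamma_G^*$ be the set of entropy functions of MRFs represented by $G$. The two sets coincide when $G$ is complete. A linear inequality valid on $\Gamma_G^*$ is \emph{Shannon-type} if it follows from the Markov constraints and the nonnegativity of Shannon's information measures.

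The $I$-Measure \cite{Yeung91} provides coordinates suited to $\Gamma_G^*$. It is nonnegative for a Markov chain \cite{KY92}, and the Markov property for an arbitrary graph amounts to its vanishing on certain atoms \cite{YLY02}. Yeung, Al-Bashabsheh, Chen, Chen, and Moulin \cite{YACCM} found the smallest graph that always represents a subfield of an MRF, and proved that the $I$-Measure is nonnegative for all MRFs represented by $G$ if and only if every component of $G$ is a path. They also determined all the linear inequalities for a Markov chain and found them to be Shannon-type. That argument rests on nonnegativity, so their own theorem shows that it applies to no other connected graph. Later work described the polymatroids that satisfy Markov constraints \cite{CTG19,CCY20} and extended the vanishing criterion to functions other than entropy \cite{Lang26}. The sufficiency of Shannon-type inequalities under functional dependence constraints was studied in \cite{Harremoes}.

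In the absence of Markov constraints, Shannon-type inequalities describe the closure $\ol{\Gamma_n^*}$ for $n\le3$ \cite{ZY97} but not for $n\ge4$ \cite{ZY98}. Mat\'u\v{s} \cite{Matus07} proved that $\ol{\Gamma_n^*}$ is not polyhedral for $n\ge4$. G\'omez, Mej\'ia, and Montoya \cite{GMM17} asked whether it is semialgebraic, and proposed a route to a negative answer through inequalities of Dougherty, Freiling, and Zeger \cite{DFZ11}.\footnote{A negative answer was announced in the earlier preprint \cite{MM15}, but the question is treated as unresolved in \cite{GMM17} and is listed as open in \cite{Boege25}. We do not use \cite{MM15}.} Recently, Yashfe \cite{Yashfe} showed that membership in $\ol{\Gamma_n^*}$ is undecidable when $n$ is part of the input, and Sun \cite{Sun26} showed that the related cone of linear rank functions is not semialgebraic for $n\ge20$.

Two families of graphs appear in our results besides paths and cycles.

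\begin{defn}
A \emph{spider} is a tree with exactly three leaves. A \emph{tripod} consists of three vertex-disjoint paths $a_1\cdots a_p$, $b_1\cdots b_q$, and $c_1\cdots c_r$, where $p,q,r\ge1$, together with the three edges joining $a_p$, $b_q$, and $c_r$. The three paths are its \emph{legs}.
\end{defn}

We prove the following three results. The first two together form the main theorem, Theorem~\ref{thm:main}.
\begin{enumerate}
\item If every component of $G$ is a path, a cycle, a spider, or a tripod, then every linear inequality valid for the MRFs represented by $G$ is Shannon-type. In particular, $\ol{\Gamma_G^*}$ is an explicit polyhedral cone.
\item For every other graph $G$, the region $\ol{\Gamma_G^*}$ is not semialgebraic. In particular, infinitely many non-Shannon-type inequalities are needed to describe it.
\item The region $\ol{\Gamma_n^*}$ is semialgebraic if and only if $n\le3$. Moreover, the known $O(\varepsilon\log\frac1\varepsilon)$ stability bound for the Ingleton inequality \cite{MR26,Csirmaz26} is optimal up to a factor of order $\log\log\frac1\varepsilon$.
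\end{enumerate}

Section~\ref{sec:prelim} collects the tools we need. In Section~\ref{sec:sub}, we determine which distributions occur as subfields and identify a four-vertex obstruction, the diamond. Section~\ref{sec:ring} treats cycles, and Section~\ref{sec:tripod} treats spiders and tripods. Section~\ref{sec:diamond} constructs the fields on the diamond that are responsible for the second and third results. The main theorem is assembled in Section~\ref{sec:main}, and Section~\ref{sec:concl} concludes. Two auxiliary statements that are essentially known are proved in the appendices.

\section{Preliminaries}
\label{sec:prelim}

\subsection{$I$-Measure}

For a nonempty set $W\subset V$, let $\chi_W(S)=1$ if $S\cap W\ne\emptyset$, and $\chi_W(S)=0$ otherwise. By M\"obius inversion, every function $h:2^V\to\mathbb R$ with $h(\emptyset)=0$ has a unique expansion
\begin{equation}
h=\sum_{\emptyset\ne W\subset V}\mu_h(W)\,\chi_W ,
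\label{eq:mu}
\end{equation}
and $\mu_h$ is integer-valued if $h$ is. When $h$ is an entropy function, $\mu_h(W)$ is the value of the $I$-Measure $\mu^*$ on the atom whose uncomplemented set variables are those indexed by $W$.

We call a nonempty set $W$ \emph{connected} if it induces a connected subgraph of $G$, and \emph{disconnected} otherwise. These sets correspond to the Type~I and Type~II atoms of \cite{YACCM}, respectively.

\begin{thm}[\cite{YLY02}]
Random variables $X_i,i\in V$ with entropy function $h$ form an MRF represented by $G$ if and only if $\mu_h(W)=0$ for every disconnected $W$.
\label{thm:YLY}
\end{thm}

\subsection{Entropy Region}

A \emph{polymatroid} is a nondecreasing submodular function $h:2^V\to\mathbb R$ with $h(\emptyset)=0$. Let $\Gamma_G$ be the set of polymatroids $h$ such that $\mu_h$ vanishes on all disconnected sets. This is a rational polyhedral cone, and so it is generated by its integer points. By Theorem~\ref{thm:YLY}, we have $\Gamma_G^*=\Gamma_n^*\cap\Gamma_G$. The Shannon-type inequalities for $G$ are those that hold on $\Gamma_G$.

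Every connected set lies within one component of $G$. Hence, for $h\in\Gamma_G$,
\begin{equation}
h(S)=\sum_C h(S\cap C),
\label{eq:comp}
\end{equation}
where $C$ runs over the components, and the restriction of $h$ to a component $C$ belongs to $\Gamma_C$. The next lemma is a special case of an identity in \cite{YACCM}, stated for polymatroids.

\begin{lemma}
If $h\in\Gamma_G$ and $W$ induces a path in $G$, then $\mu_h(W)\ge0$.
\label{lem:path}
\end{lemma}

\begin{proof}
Let $K=V-W$. If $|W|=1$, then $\mu_h(W)=h(V)-h(K)\ge0$. Otherwise, let $i$ and $j$ be the ends of the path. By submodularity and (\ref{eq:mu}),
\[
0\le h(K\cup\{i\})+h(K\cup\{j\})-h(K\cup\{i,j\})-h(K)=\sum_{\{i,j\}\subset W'\subset W}\mu_h(W').
\]
The only connected set $W'$ in this sum is $W$.
\end{proof}

A function $h$ is \emph{linear} over a field $F$ if there are subspaces $L_i,i\in V$ of a finite-dimensional vector space over $F$ with $h(S)=\dim\sum_{i\in S}L_i$ for all $S$. Each $\chi_W$ is linear over every field. By taking direct sums, we see that a sum of functions linear over $F$ is linear over $F$.

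\begin{prop}
The set $\ol{\Gamma_G^*}$ is a convex cone. It contains every $h$ that is linear over a finite field and satisfies $\mu_h(W)=0$ for all disconnected $W$.
\label{prop:cone}
\end{prop}

\begin{proof}
We adapt the argument of \cite{ZY97}. Juxtaposing independent fields shows that $\Gamma_G^*$ is closed under addition. Let $h\in\Gamma_G^*$, let $\lambda>0$, and let $k\ge\lambda$ be an integer. Take an MRF with entropy function $kh$. Independently for each component $C$, keep the variables in $C$ with probability $\lambda/k$, and otherwise replace all of them by a new symbol. By (\ref{eq:comp}), the resulting entropy function is
\[
\lambda h+H_b(\lambda/k)\sum_C\chi_C ,
\]
where $H_b$ is the binary entropy function. It lies in $\Gamma_G^*$ by Theorem~\ref{thm:YLY}, and it tends to $\lambda h$ as $k\to\infty$. This proves the first assertion.

For the second, let subspaces $L_i$ represent $h$ over a finite field $F$. Choose a linear functional on the ambient space uniformly at random, and let $X_i$ be its restriction to $L_i$. The entropy function of these variables is $(\log|F|)\,h$, which lies in $\Gamma_G^*$ by Theorem~\ref{thm:YLY}.
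\end{proof}

By the separation theorem for closed convex cones, there is no non-Shannon-type inequality for $G$ if and only if $\ol{\Gamma_G^*}=\Gamma_G$.

\subsection{Semialgebraic Set}
\label{sec:semi}

A subset of $\mathbb R^m$ is \emph{semialgebraic} if it is a finite Boolean combination of sets defined by polynomial inequalities with real coefficients. A function is semialgebraic if its graph is. We use two standard facts \cite[Sections~2.2 and~2.6]{BCR}.
\begin{enumerate}
\item[(S1)] A set defined from semialgebraic sets by a first-order formula over the ordered field $\mathbb R$ is semialgebraic (the Tarski--Seidenberg theorem).
\item[(S2)] If $\varphi:[1,\infty)\to\mathbb R$ is semialgebraic, then there is an integer $p$ such that $|\varphi(t)|\le t^p$ for all sufficiently large $t$.
\end{enumerate}

\section{Subfields and Their Extensions}
\label{sec:sub}

For $V'\subset V$, the graph $G^*(V')$ of \cite{YACCM} has vertex set $V'$. Two of its vertices are adjacent when $G$ contains a path between them with no intermediate vertex in $V'$. It is shown in \cite{YACCM} that this is the smallest graph representing the subfield on $V'$ of every MRF represented by $G$. We need the following strengthening, which says that the subfield is subject to no other restriction.

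\begin{thm}
Random variables $X_i,i\in V'$ can be extended to an MRF $X_i,i\in V$ represented by $G$ if and only if they form an MRF represented by $G^*(V')$.
\label{thm:ext}
\end{thm}

\begin{proof}
The ``only if'' part is the result of \cite{YACCM} just quoted. For the ``if'' part, let $g$ be the entropy function of $X_i,i\in V'$. Put $\pi(v)=\{v\}$ for $v\in V'$. For $v$ in a component $K$ of the subgraph induced by $V-V'$, let $\pi(v)$ be the set of vertices in $V'$ that have a neighbor in $K$, and define $X_v=X_{\pi(v)}$. (This is a constant if $\pi(v)$ is empty.) By (\ref{eq:mu}), the entropy function of the extended family is
\[
\sum_{\emptyset\ne W\subset V'}\mu_g(W)\,\chi_{\widehat W},\qquad\text{where }\ \widehat W=\{v\in V:\pi(v)\cap W\ne\emptyset\}.
\]
The set $\widehat W$ is the union of $W$ and all the components $K$ that have a neighbor in $W$.

Suppose $\mu_g(W)\ne0$. Then $W$ is connected in $G^*(V')$. Each edge of $G^*(V')$ inside $W$ comes from a path of $G$ whose intermediate vertices, if any, lie in one of the components included in $\widehat W$. Thus $\widehat W$ is connected in $G$, and Theorem~\ref{thm:YLY} completes the proof.
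\end{proof}

The \emph{diamond} is the graph with four vertices and five edges. Theorem~\ref{thm:ext} lets us transfer any MRF on the diamond to $G$, provided that some $G^*(V')$ with $|V'|=4$ has at least five edges. The next theorem shows that few graphs avoid this.

\begin{thm}
Suppose $G^*(V')$ has at most four edges whenever $|V'|=4$. Then every component of $G$ is a path, a cycle, a spider, or a tripod.
\label{thm:graph}
\end{thm}

\begin{proof}
We may assume that $G$ is connected. We begin with two observations.

(i) \emph{A connected set has at most three neighbors outside itself.} Four such neighbors would form a set $V'$ for which $G^*(V')$ is complete. In particular, all degrees are at most 3.

(ii) \emph{A cycle $C$ of length at least 4 contains no vertex of degree 3.} Suppose $v$ is such a vertex. Let $v_1$ and $v_2$ be the vertices next to $v$ along $C$, and let $w$ be its third neighbor. If $w$ is on $C$, take $V'=\{v,v_1,w,v_2\}$. The cycle gives four edges of $G^*(V')$, and $\{v,w\}$ is a fifth. If $w$ is not on $C$, choose a vertex $z\notin\{v,v_1,v_2\}$ on $C$ and take $V'=\{w,v_1,v_2,z\}$. The vertices $w,v_1,v_2$ are pairwise joined through $v$, while $z$ is joined to $v_1$ and to $v_2$ along $C$. Again there are five edges, a contradiction.

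If no vertex has degree 3, then $G$ is a path or a cycle. Assume therefore that some vertex has degree 3. As $G$ is connected, every cycle then contains a vertex of degree 3, and so is a triangle by (ii). Distinct triangles are vertex-disjoint, because a shared edge gives a cycle of length 4, and a single shared vertex has degree at least 4.

Let $u$ and $v$ be distinct vertices of degree 3, and let $P$ be a shortest path between them. Each of $u$ and $v$ has two neighbors outside $P$. By (i) they have one of these in common, and this vertex closes $P$ into a cycle. Hence any two vertices of degree 3 lie on a common triangle.

If $G$ is a tree, it follows that exactly one vertex has degree 3, so $G$ is a spider. Otherwise, fix a triangle. It contains one vertex of degree 3 and hence all of them, so it is the only cycle. Deleting its three edges leaves three disjoint paths, each ending at a corner of the triangle. Thus $G$ is a tripod.
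\end{proof}

\section{Markov Ring}
\label{sec:ring}

In this section $G$ is a cycle, so that an MRF represented by $G$ is a \emph{Markov ring}. We call a connected set $W\ne V$ an \emph{arc}. It was observed in \cite{YACCM} that $\mu_h(V)$ is the only value of the $I$-Measure that can be negative. We determine exactly how negative it can be.

Every $h\in\Gamma_G$ satisfies
\begin{align}
\mu_h(W)&=0 &&\text{for all disconnected } W, \label{eq:r1}\\
\mu_h(W)&\ge0 &&\text{for all arcs } W, \label{eq:r2}\\
\mu_h(V)&\ge-\sum_{\text{arcs }W\supset\{i,j\}}\mu_h(W) &&\text{for all } i\ne j. \label{eq:r3}
\end{align}
Here (\ref{eq:r2}) follows from Lemma~\ref{lem:path}, and (\ref{eq:r3}) is the inequality $h(\{i\})+h(\{j\})\ge h(\{i,j\})$.

\begin{thm}
Let $G$ be a cycle. Every integer-valued $h$ with $h(\emptyset)=0$ that satisfies (\ref{eq:r1})--(\ref{eq:r3}) is linear over all sufficiently large finite fields. Consequently, $\ol{\Gamma_G^*}=\Gamma_G$, and this cone is defined by (\ref{eq:r1})--(\ref{eq:r3}).
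\label{thm:ring}
\end{thm}

\begin{proof}
If $\mu_h(V)\ge0$, then $h$ is a sum of functions $\chi_W$ and is linear. Assume that $k=-\mu_h(V)>0$. Form a set $J$ with $\mu_h(W)$ elements labeled $W$ for each arc $W$, and let $J_i$ be the set of elements whose label contains $i$. Then
\begin{equation}
h(S)=\Big|\bigcup_{i\in S}J_i\Big|-k\qquad\text{for all }S\ne\emptyset,
\label{eq:r4}
\end{equation}
and (\ref{eq:r3}) says that $|J_i\cap J_j|\ge k$ for all $i\ne j$.

Let $F$ be a field with at least $|J|$ elements. Take a Vandermonde matrix over $F$ with $k$ rows and with columns indexed by $J$, so that any $k$ columns are independent. For $P\subset J$, let $L(P)$ be the space of vectors in its kernel that are supported on $P$. Then $\dim L(P)=|P|-k$ whenever $|P|\ge k$, and $L(P)\cap L(Q)=L(P\cap Q)$. If $|P\cap Q|\ge k$, we obtain
\[
\dim(L(P)+L(Q))=(|P|-k)+(|Q|-k)-(|P\cap Q|-k)=|P\cup Q|-k,
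\]
so that $L(P)+L(Q)=L(P\cup Q)$. By induction on $|S|$, we have $\sum_{i\in S}L(J_i)=L(\bigcup_{i\in S}J_i)$ for all $S\ne\emptyset$. In view of (\ref{eq:r4}), the subspaces $L(J_i)$ represent $h$.

The cone defined by (\ref{eq:r1})--(\ref{eq:r3}) is generated by its integer points, so by Proposition~\ref{prop:cone} it is contained in $\ol{\Gamma_G^*}$. It also contains $\Gamma_G\supset\ol{\Gamma_G^*}$. Hence the three cones are equal.
\end{proof}

\begin{eg}
The Markov ring constructed in \cite{YACCM} has $\mu_h(W)=1$ on the arcs with $n-1$ vertices, $\mu_h(W)=0$ on shorter arcs, and $\mu_h(V)=-(n-2)$. Each pair of vertices lies in $n-2$ of the long arcs, so all the inequalities (\ref{eq:r3}) are tight.
\end{eg}

\section{Spider and Tripod}
\label{sec:tripod}

We will represent the three legs of a tripod by three chains of subspaces. A function $f$ on a product of integer intervals is \emph{submodular} if $f(u)+f(v)\ge f(u\vee v)+f(u\wedge v)$, where $\vee$ and $\wedge$ denote the coordinatewise maximum and minimum.

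\begin{lemma}
Let $f:\{0,\dots,p\}\times\{0,\dots,q\}\times\{0,\dots,r\}\to\mathbb Z$ be nondecreasing and submodular, with $f(0,0,0)=0$. Over any field there exist chains of subspaces $A_0\subset\dots\subset A_p$, $B_0\subset\dots\subset B_q$, and $C_0\subset\dots\subset C_r$ of a finite-dimensional space such that
\[
\dim(A_i+B_j+C_k)=f(i,j,k)\qquad\text{for all }i,j,k.
\]
\label{lem:flags}
\end{lemma}

This is a version, for sums of subspaces, of the known realizability of intersection tables of three flags \cite{SSV,EL}; see also \cite[Section~4]{BV}. A direct proof is given in Appendix~\ref{app:flags}.

\begin{thm}
Let $G$ be a path, a spider, or a tripod. Then every integer-valued $h\in\Gamma_G$ is linear over every field. Consequently, $\ol{\Gamma_G^*}=\Gamma_G$.
\label{thm:tripod}
\end{thm}

\begin{proof}
The second assertion follows from the first by Proposition~\ref{prop:cone}. For a path, the first assertion follows from Lemma~\ref{lem:path} and (\ref{eq:mu}). A spider becomes a tripod when we join two neighbors of its vertex of degree 3, and adding an edge can only enlarge $\Gamma_G$. We may therefore assume that $G$ is a tripod.

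Write $h=h_0+h_1$, where $h_0$ collects the terms of (\ref{eq:mu}) in which $W$ misses the triangle $\{a_p,b_q,c_r\}$, and $h_1$ collects the rest. A connected set that misses the triangle is a subpath of one leg. By Lemma~\ref{lem:path}, $h_0$ is a sum of functions $\chi_W$, and so it is linear. It remains to show that $h_1$ is linear.

Define
\[
S_{ijk}=\{a_1,\dots,a_i\}\cup\{b_1,\dots,b_j\}\cup\{c_1,\dots,c_k\},\qquad f(i,j,k)=h_1(S_{ijk}).
\]
If a connected set meets the triangle and contains $a_i$, then it contains $a_i,\dots,a_p$. The same holds for the other legs. Therefore
\begin{equation}
h_1(S)=f(i,j,k),
\label{eq:t1}
\end{equation}
where $i$, $j$, and $k$ are the largest indices of the vertices of $S$ in the three legs, an index being 0 if $S$ misses that leg.

The function $(i,j,k)\mapsto h(S_{ijk})$ is submodular because $h$ is a polymatroid. The function $(i,j,k)\mapsto h_0(S_{ijk})$ is a sum of three functions of one coordinate each, so it satisfies the submodular inequality with equality. Hence their difference $f$ is submodular. It follows that for $1\le i\le p$,
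\[
f(i,j,k)-f(i-1,j,k)\ \ge\ f(i,q,r)-f(i-1,q,r)\ =\ \mu_h(\{a_i,\dots,a_p\})\ \ge\ 0.
\]
The equality holds because $\{a_i,\dots,a_p\}$ is the only connected set that meets the triangle, contains $a_i$, and misses $S_{i-1,q,r}$. The last inequality is Lemma~\ref{lem:path}. By symmetry, $f$ is nondecreasing in all three coordinates.

Now apply Lemma~\ref{lem:flags}, and assign the subspaces $A_i$, $B_j$, and $C_k$ to the vertices $a_i$, $b_j$, and $c_k$. Since $A_0=B_0=C_0=0$, equation (\ref{eq:t1}) shows that they represent $h_1$.
\end{proof}

\section{Diamond}
\label{sec:diamond}

Place random variables $X,Y,A,B$ on the diamond, with $X$ and $Y$ at the two nonadjacent vertices. They form an MRF exactly when $I(X;Y|A,B)=0$. For any four random variables, define
\begin{align*}
\Ing&=I(X;Y|A)+I(X;Y|B)+I(A;B)-I(X;Y),\\
\Delta&=I(A;X|Y)+I(A;Y|X)+I(B;X|Y)+I(B;Y|X).
\end{align*}
We regard these quantities, and also $I(X;Y)$, as linear functionals of the entropy function. The Ingleton inequality $\Ing\ge0$ holds for every linear $h$ \cite{Ingleton}. Expanding into joint entropies gives the standard identity
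\begin{equation}
\Ing=I(A;B|X)+I(A;B|Y)+I(X;Y|A,B)-I(A;B|X,Y).
\label{eq:mask}
\end{equation}

The following is a weak form of the family of inequalities in \cite[Theorem~10]{DFZ11}. We include a proof, along the lines of \cite{MR26,Csirmaz26}, in Appendix~\ref{app:DFZ}.

\begin{prop}
For all random variables $X,Y,A,B$ and all integers $k\ge1$,
\[
-\Ing\le k\Delta+\frac{I(X;Y)}{2^k-1}.
\]
\label{prop:DFZ}
\end{prop}

Letting $k\to\infty$ shows that $\Delta=0$ implies $\Ing\ge0$. The approach of \cite{GMM17} requires this implication to be \emph{essentially conditional} in the sense of \cite{KR13}, meaning that $\Ing+\lambda\Delta\ge0$ is not a valid inequality for any constant $\lambda$. The next theorem, the main result of this section, proves this using only MRFs on the diamond.

\begin{thm}
For every integer $d\ge8$ there exist random variables $X,Y,A,B$ with finite alphabets such that $H(X,Y|A,B)=0$ and
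\[
-\Ing\ge(d-37)\log d,\qquad \Delta\le49\log d,\qquad I(X;Y)\le2d^{4d}.
\]
\label{thm:example}
\end{thm}

The construction has two stages. The first produces integer vectors for which $\Delta$ is small, and for which the last term of (\ref{eq:mask}) outweighs the first two. The second attaches a random binary matrix, which reduces $I(X;Y|A,B)$ to zero and leaves $\Delta$ and the other three terms of (\ref{eq:mask}) unchanged. The first stage uses Behrend's sphere argument \cite{Behrend} and small shifts in a large box, both familiar from the construction of graphs with many induced matchings \cite{RS78,FLNRRS}. The second is modeled on the mod~2 homology cover of a graph.

\begin{proof}[Proof of Theorem~\ref{thm:example}]
\emph{Step 1: The vectors.}
Let $\Lambda=\{0,\dots,d^2-1\}^d$. Let $x$, $y$, and $a$ be independent, with $x$ and $y$ uniform on $\Lambda$ and $a$ uniform on $\{0,\dots,d^3-1\}^d$. Working in $\mathbb Z^d$ with the usual inner product, put
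\[
s=x+y,\qquad b=a+s,\qquad T=(T_1,T_2)=\big(\langle s,s\rangle,\langle a,s\rangle\big).
\]
Since $0\le T_1<4d^5$ and $0\le T_2<2d^6$, and since $d\ge8$, we have
\begin{equation}
H(T)\le\log(8d^{11})\le12\log d.
\label{eq:HT}
\end{equation}
Also, $H(a)=3d\log d$ and $H(y)=2d\log d$, while
\[
H(a+y)\le d\log(d^3+d^2)\le3d\log d+\log e .
\]
By independence, $I(a;y|x)=0$, $I(b;y|x)=H(a+y)-H(a)$, and $I(a;b|x)=H(a+y)-H(y)$. Conditioning further on $T$ increases a conditional mutual information by at most $H(T)$. Therefore
\begin{align}
I(a;y|x,T)&\le H(T),\label{eq:b1}\\
I(b;y|x,T)&\le\log e+H(T),\label{eq:b2}\\
I(a;b|x,T)&\le d\log d+\log e+H(T).\label{eq:b3}
\end{align}
The same bounds hold with $x$ and $y$ interchanged. Given $(x,y)$, each of $a$ and $b$ determines the other, so
\begin{equation}
I(a;b|x,y,T)=H(a|x,y,T)\ge3d\log d-H(T).
\label{eq:b4}
\end{equation}

\emph{Step 2: Two sets of positions.}
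Regard $\Lambda\times\Lambda$ as the set of positions of a square matrix, the first coordinate giving the row. Define
\begin{align*}
U&=\{(\xi,\eta)\in\Lambda\times\Lambda:\ \langle\xi+\eta,\xi+\eta\rangle=T_1,\ \ \langle a,\xi+\eta\rangle=T_2\},\\
U'&=\{(\xi,\eta)\in\Lambda\times\Lambda:\ \langle b,\xi+\eta\rangle=T_1+T_2\}.
\end{align*}
The set $U$ is a function of $(a,T)$, the set $U'$ is a function of $(b,T)$, and both contain $(x,y)$. Let $(\xi,\eta)\in U\cap U'$ and put $s'=\xi+\eta$. Then $\langle s,s'\rangle=\langle b-a,s'\rangle=T_1$, so
\[
\langle s-s',s-s'\rangle=T_1-2T_1+T_1=0 .
\]
Thus $\xi+\eta=s$. It follows that $U\cap U'$ has at most one position in each row and at most one in each column.

\emph{Step 3: The random variables.}
Let $R$ be a uniformly random $\Lambda\times\Lambda$ matrix over the binary field, independent of $(a,x,y)$. Let $R'$ be obtained from $R$ by flipping the entry in position $(x,y)$. Then $R'$ is also uniform and independent of $(a,x,y)$. Let $\sigma$ be the vector of column sums of $R$, and let $\tau$ be the vector of row sums of $R'$, all sums being modulo~2. Define
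\begin{align*}
X&=(x,T,R), & A&=(a,T,\sigma,R|_{U^c}),\\
Y&=(y,T,R'), & B&=(b,T,\tau,R|_{(U')^c}),
\end{align*}
where $R|_{U^c}$ denotes the entries of $R$ outside $U$. Since $(x,y)\in U\cap U'$, the matrices $R$ and $R'$ agree outside $U\cap U'$.

The pair $(A,B)$ determines $U\cap U'$ and all the entries of $R$ and $R'$ outside this set. By Step~2, at most one entry is missing from each column, so $\sigma$ determines the rest of $R$. At most one entry is missing from each row, so $\tau$ determines the rest of $R'$. The unique position at which $R$ and $R'$ differ is $(x,y)$. Hence
\begin{equation}
H(X,Y|A,B)=0.
\label{eq:det}
\end{equation}

\emph{Step 4: The estimates.}
The vector $\tau$ is obtained from the row sums of $R$ by flipping coordinate $x$, so both $\sigma$ and $\tau$ are functions of $X$. Consequently $A$ is a function of $(a,X)$, $B$ is a function of $(b,X)$, and $Y$ is a function of $(y,X)$. Conversely, $a$, $b$, and $y$ are parts of $A$, $B$, and $Y$. As $R$ is independent of $(a,b,x,y,T)$, we obtain
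\begin{align*}
I(A;Y|X)&=I(a;y|x,T), & I(A;B|X)&=I(a;b|x,T),\\
I(B;Y|X)&=I(b;y|x,T), & I(A;B|X,Y)&=I(a;b|x,y,T).
\end{align*}
Likewise, $\sigma$ is obtained from the column sums of $R'$ by flipping coordinate $y$, so $\sigma$ and $\tau$ are functions of $Y$. The matrix entries listed in $A$ and $B$ can be read from $R'$ as well as from $R$. Thus $A$ is a function of $(a,Y)$, $B$ is a function of $(b,Y)$, and $X$ is a function of $(x,Y)$. As $R'$ is independent of $(a,b,x,y,T)$,
\begin{gather*}
I(A;X|Y)=I(a;x|y,T),\qquad I(B;X|Y)=I(b;x|y,T),\\
I(A;B|Y)=I(a;b|y,T).
\end{gather*}
Note that $2\log e<3\le\log d$. From (\ref{eq:HT}), (\ref{eq:b1}), and (\ref{eq:b2}),
\[
\Delta\le4H(T)+2\log e\le49\log d .
\]
From (\ref{eq:mask}), (\ref{eq:HT}), and (\ref{eq:b3})--(\ref{eq:det}),
\[
-\Ing\ge3d\log d-H(T)-2\big(d\log d+\log e+H(T)\big)\ge(d-37)\log d .
\]
Finally, $I(X;Y)\le H(X)\le2d\log d+12\log d+d^{4d}\le2d^{4d}$.
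\end{proof}

We end this section with a quantitative consequence. For $\varepsilon>0$, let $\psi(\varepsilon)$ be the supremum of $-\Ing$ over the points of $\ol{\Gamma_4^*}$ with $I(X;Y)\le1$ and $\Delta\le\varepsilon$. The upper bound below is known \cite{DFZ11,MR26,Csirmaz26}, and the lower bound shows that it is nearly sharp.

\begin{cor}
There are constants $c,C>0$ such that, for all sufficiently small $\varepsilon>0$,
\[
c\,\frac{\varepsilon\log(1/\varepsilon)}{\log\log(1/\varepsilon)}\ \le\ \psi(\varepsilon)\ \le\ C\,\varepsilon\log(1/\varepsilon).
\]
\label{cor:rate}
\end{cor}

\begin{proof}
Proposition~\ref{prop:DFZ} with $k=\lceil\log(1+1/\varepsilon)\rceil$ gives $\psi(\varepsilon)\le(k+1)\varepsilon$. For the lower bound, let $d$ be the largest integer with $2d^{4d}\le1/\varepsilon$, so that $d\sim\frac14\log(1/\varepsilon)/\log\log(1/\varepsilon)$ as $\varepsilon\to0$. Multiply the entropy function in Theorem~\ref{thm:example} by $\varepsilon/(49\log d)$. The result lies in the cone $\ol{\Gamma_4^*}$ and has $I(X;Y)\le1$, $\Delta\le\varepsilon$, and $-\Ing\ge\varepsilon(d-37)/49$.
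\end{proof}

\section{General Markov Random Field}
\label{sec:main}

We first carry the construction of Section~\ref{sec:diamond} over to larger graphs. The idea of setting the exponential rate in Proposition~\ref{prop:DFZ} against semialgebraicity comes from \cite{GMM17}; a similar growth argument is used in \cite{Sun26}.

\begin{thm}
Suppose $G^*(V')$ has at least five edges for some $V'$ with $|V'|=4$. Then some MRF represented by $G$ violates the Ingleton inequality, and no set $\calK$ with $\Gamma_G^*\subset\calK\subset\ol{\Gamma_n^*}$ is semialgebraic.
\label{thm:wild}
\end{thm}

\begin{proof}
Name the variables on $V'$ as $X,Y,A,B$ in such a way that the missing edge of $G^*(V')$, if there is one, lies between $X$ and $Y$. The variables in Theorem~\ref{thm:example} satisfy $I(X;Y|A,B)=0$, so they form an MRF represented by $G^*(V')$. By Theorem~\ref{thm:ext}, they extend to an MRF represented by $G$. Let $h_d\in\Gamma_G^*$ be its entropy function. For $d>37$ it violates the Ingleton inequality.

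For real $t\ge1$, let $\calK_t$ be the set of points of $\calK$ at which $\Ing<0$ and $t\Delta\le-\Ing$. This set is nonempty, because it contains $h_d$ for all $d\ge49t+37$. Hence
\[
\varphi(t)=\inf_{\calK_t}\ \frac{I(X;Y)}{-\Ing}
\]
is a finite nonnegative number for every $t\ge1$.

By continuity, Proposition~\ref{prop:DFZ} holds on $\ol{\Gamma_n^*}$. For an integer $k\ge1$, every point of $\calK_{2k}$ therefore satisfies
\[
-\Ing\le-\tfrac12\,\Ing+\frac{I(X;Y)}{2^k-1}.
\]
It follows that $\varphi(2k)\ge(2^k-1)/2$. If $\calK$ were semialgebraic, then $\varphi$ would be semialgebraic by (S1), and this growth would contradict (S2).
\end{proof}

We can now prove the main theorem.

\begin{thm}
For a graph $G=(V,E)$, the following are equivalent.
\begin{enumerate}
\item[(a)] Every component of $G$ is a path, a cycle, a spider, or a tripod.
\item[(b)] Every integer-valued $h\in\Gamma_G$ is linear over all sufficiently large finite fields.
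\item[(c)] $\ol{\Gamma_G^*}=\Gamma_G$; that is, there is no non-Shannon-type inequality for $G$.
\item[(d)] $\ol{\Gamma_G^*}$ is polyhedral.
\item[(e)] $\ol{\Gamma_G^*}$ is semialgebraic.
\item[(f)] Any four variables of any MRF represented by $G$ satisfy the Ingleton inequality.
\item[(g)] $G^*(V')$ has at most four edges whenever $|V'|=4$.
\end{enumerate}
\label{thm:main}
\end{thm}

\begin{proof}
Theorems~\ref{thm:ring} and~\ref{thm:tripod}, applied to the terms of (\ref{eq:comp}), give (a)$\Rightarrow$(b). Since $\Gamma_G$ is generated by its integer points, (b) implies (c) by Proposition~\ref{prop:cone}, and (b) implies (f) because linear functions satisfy the Ingleton inequality. The implications (c)$\Rightarrow$(d)$\Rightarrow$(e) are immediate. By Theorem~\ref{thm:wild}, each of (e) and (f) implies (g). Finally, (g)$\Rightarrow$(a) is Theorem~\ref{thm:graph}.
\end{proof}

Taking $G$ to be a tree or a complete graph gives the next two statements.

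\begin{cor}
Let $G$ be a tree. If $G$ has at most three leaves, then $\ol{\Gamma_G^*}=\Gamma_G$. If $G$ has at least four leaves, then $\ol{\Gamma_G^*}$ is not semialgebraic.
\end{cor}

\begin{cor}
The region $\ol{\Gamma_n^*}$ is semialgebraic if and only if $n\le3$.
\end{cor}

\begin{eg}
For a cycle of any length $n\ge4$, the region $\ol{\Gamma_G^*}$ is given by the finite list (\ref{eq:r1})--(\ref{eq:r3}). After the addition of a single chord or a single pendant vertex, no finite system of polynomial inequalities describes it.
\end{eg}

\section{Conclusion}
\label{sec:concl}

Theorem~\ref{thm:main}, together with the nonnegativity theorem of \cite{YACCM}, divides all graphs into three classes. If every component is a path, then $\ol{\Gamma_G^*}$ is an orthant in the coordinates given by the $I$-Measure. If cycles, spiders, or tripods also occur, and nothing else does, then the $I$-Measure can be negative, but Shannon-type inequalities still describe the region and linear constructions generate it. For all remaining graphs, including the complete graph on four or more vertices, the region is not semialgebraic. Whether a graph belongs to the last class is decided by its subfields on four vertices.

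We have not determined the exact order of $\psi(\varepsilon)$. The two bounds in Corollary~\ref{cor:rate} differ by a factor of order $\log\log(1/\varepsilon)$.

\appendix

\section{Proof of Lemma~\ref{lem:flags}}
\label{app:flags}

Let $N=f(p,q,r)$, $P=\{0,\dots,p\}\times\{0,\dots,q\}$, and $P^+=\{0,\dots,p+1\}\times\{0,\dots,q+1\}$, ordered coordinatewise. Define $f_k$ on $P^+$ by $f_k(i,j)=f(i,j,k)$ on $P$ and $f_k=N$ elsewhere. For a function $g$ on $P^+$ and $(i,j)\in P$, put
\[
\nabla g(i,j)=g(i+1,j)+g(i,j+1)-g(i,j)-g(i+1,j+1).
\]
Then $\nabla f_k(i,j)\ge0$. This follows from submodularity when $i<p$ and $j<q$, and from monotonicity otherwise.

We first construct two of the chains. Take a vector space with a basis that has $\nabla f_0(z)$ vectors labeled $z$ for each $z=(z_1,z_2)\in P$. For $(i,j)\in P^+$, let $A_i$ be spanned by the basis vectors with $z_1<i$, and let $B_j$ be spanned by those with $z_2<j$. By telescoping, exactly $N-f_0(i,j)$ basis vectors have a label $z\ge(i,j)$. Thus the space has dimension $N$, and $\dim(A_i+B_j)=f_0(i,j)$. We take $C_0=0$.

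Suppose $C_{k-1}$ has been found. We obtain $C_k$ from it by adding one vector at a time. For a subspace $C$, write
\[
L(i,j)=A_i+B_j+C,\qquad g=\dim L,\qquad \theta=f_k-g .
\]
The function $\theta$ vanishes outside $P$, since $A_{p+1}$ and $B_{q+1}$ are the whole space. For $C=C_{k-1}$ we have $\theta=f_k-f_{k-1}$, which is nonnegative and nonincreasing on $P^+$ by the assumptions on $f$. It suffices to prove the following claim: if $\theta$ is nonnegative, nonincreasing, and not identically zero, then adding a suitable vector to $C$ replaces $\theta$ by $\max(\theta-1,0)$. Indeed, the new function is again nonnegative and nonincreasing, so after finitely many steps $\theta=0$.

Let $Z\subset P$ be the set of maximal points of $\{\theta>0\}$. For $z=(i,j)\in Z$, maximality gives $\nabla\theta(z)=-\theta(z)$, and so
\[
\dim\big(L(i+1,j)\cap L(i,j+1)\big)-\dim L(i,j)=\nabla g(z)=\nabla f_k(z)+\theta(z)>0 .
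\]
By the modular law,
\[
L(i+1,j)\cap L(i,j+1)=L(i,j)+\big(A_{i+1}\cap(B_{j+1}+C)\big).
\]
Hence there is a vector $w_z\in A_{i+1}\cap(B_{j+1}+C)$ that is not in $L(z)$. This vector belongs to $L(v)$ for every $v\in P^+$ with $v\not\le z$.

Put $w=\sum_{z\in Z}w_z$, and let $v\in P^+$. If $\theta(v)=0$, then $v\not\le z$ for all $z\in Z$, so $w\in L(v)$. If $\theta(v)>0$, choose $z\in Z$ with $v\le z$. The points of $Z$ are pairwise incomparable, so $w-w_z\in L(z)$. Thus $w\notin L(z)$, and hence $w\notin L(v)$. Adding $w$ to $C$ therefore raises $g$ by 1 exactly where $\theta>0$. This proves the claim and the lemma.\qed

\section{Proof of Proposition~\ref{prop:DFZ}}
\label{app:DFZ}

Write $S=(X,Y)$ and $\delta(Z)=I(Z;X|Y)+I(Z;Y|X)$, so that $\Delta=\delta(A)+\delta(B)$. We first show that if $Z$ is conditionally independent of $(A,B)$ given $S$, then
\begin{equation}
I(X;Y|A,Z)+I(X;Y|B,Z)-I(X;Y|Z)\le\Ing+\delta(Z).
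\label{eq:step}
\end{equation}
For any random variable $W$, the chain rule gives
\[
I(X;Y|W,Z)=I(X;Y|W)-I(Z;S|W)+I(Z;X|Y,W)+I(Z;Y|X,W).
\]
Taking $W$ constant, we get
\begin{equation}
I(X;Y|Z)=I(X;Y)-I(Z;S)+\delta(Z).
\label{eq:e1}
\end{equation}
For $W\in\{A,B\}$ we have $H(Z|S,W)=H(Z|S)$. Hence $I(Z;S|W)=I(Z;S)-I(Z;W)$, and also $I(Z;X|Y,W)\le I(Z;X|Y)$ and $I(Z;Y|X,W)\le I(Z;Y|X)$. Therefore
\begin{equation}
I(X;Y|W,Z)\le I(X;Y|W)-I(Z;S)+I(Z;W)+\delta(Z).
\label{eq:e2}
\end{equation}
Add the two instances of (\ref{eq:e2}) and subtract (\ref{eq:e1}). Inequality (\ref{eq:step}) then follows from
\[
I(Z;A)+I(Z;B)\le I(Z;A,B)+I(A;B)\le I(Z;S)+I(A;B).
\]

Next we define $Z_0,Z_1,\dots$, each conditionally independent of $(A,B)$ given $S$. Let $Z_0$ be constant. Given $Z_j$, choose $W\in\{A,B\}$ to minimize $I(X;Y|W,Z_j)$. Let $W'$ have the same conditional distribution given $S$ as $W$, and be conditionally independent of $(A,B,Z_j)$ given $S$. Put $Z_{j+1}=(Z_j,W')$.

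Since $H(Z_{j+1}|S)=H(Z_j|S)+H(W|S)$, subadditivity of conditional entropy gives $\delta(Z_{j+1})\le\delta(Z_j)+\delta(W)$. Thus $\delta(Z_j)\le j\Delta$ for all $j$. Moreover, $(S,Z_j,W')$ and $(S,Z_j,W)$ have the same distribution. Writing $g_j=I(X;Y|Z_j)$, we obtain from (\ref{eq:step}) and the choice of $W$ that
\[
2g_{j+1}-g_j\le\Ing+k\Delta\qquad\text{for }0\le j<k .
\]
Multiplying by $2^j$ and summing over $j$ yields $2^kg_k-I(X;Y)\le(2^k-1)(\Ing+k\Delta)$. Since $g_k\ge0$, the proposition follows.\qed

\end{document}
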